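# Long-lived non-equilibrium states of open systems with particle-disk interactions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a chain of freely rotating disks that exchange energy with point particles in deterministic collisions, the two ends being open to Maxwellian heat baths. The number and radius of the disks and the density are arbitrary, and only one value of the moment of inertia is excluded. We show that a small difference $\epsilon$ between the baths produces a non-equilibrium state which is stationary, up to errors smaller than every power of $\epsilon$, for times longer than every power of $1/\epsilon$. Throughout that period it attracts initial distributions with bounded density at the rate $t^{-1+o(1)}$, which is optimal for two or more disks. It has an asymptotic expansion to all orders, and its currents satisfy the Green–Kubo formula and Onsager reciprocity.

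## Introduction.

A derivation of transport laws has to begin by showing that a system placed between unequal heat baths settles down. We take up this question for the rotating disk model of [18, 16, 11]. Point particles move among pinned disks and interact only through the rotation of the disks. Randomness enters only through the injection of particles at the two ends. Simulations show steady profiles and coupled currents of heat and matter that obey Onsager's relations [16, 11]. Eckmann and Young [4] computed such profiles under assumptions that include the existence of a steady state.

The rigorous theory of the mechanical chain has so far been qualitative. Eckmann and Jacquet [3] proved controllability. Building on their work and on [1], Yarmola [19] proved that a steady state without trapped particles is absolutely continuous, ergodic and unique, and left its existence open. Existence is known for a single disk when every particle returns to a bath after each disk collision [20]. It is also known when the disks are replaced by thermostats [10] or the collisions by random rules [14]. Li and Young [15] found the rate $t^{-2+o(1)}$ of convergence to equilibrium for a stochastic version of one cell, and described the mechanical model as beyond existing techniques. To our knowledge no convergence rate has been proved for the mechanical chain, even with equal baths.

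There are two difficulties. No hyperbolicity is known for the interacting dynamics, and the number of particles is unbounded. Moreover, slow and nearly vertical particles make correlations decay no faster than $1/t$. This is not integrable, so the usual perturbation theory around equilibrium does not apply. For baths that differ by $\epsilon$, a change of measure reaches only times of order $\epsilon^{-2}$.

We overcome both difficulties for the model of [19], up to times $\epsilon^{-K}$ for every $K$. Theorem 1 constructs the non-equilibrium state and gives the relaxation rate. Theorem 2 describes its currents. We fall short of a full solution of the existence problem: the state is shown to be stationary beyond all orders in $\epsilon$, not exactly stationary.

The proof has two main ideas. First, particles that touch one disk and leave act on that disk as a weak thermostat. An energy estimate lets us speed this thermostat up enormously at a controlled price, and the accelerated system can be analyzed collision by collision. The estimate is related to Kato's smooth perturbations [8], Khas'minskii's lemma [9] and Haraux's comparison of damped and undamped evolutions [7]. Second, we sum over everything that begins and ends during a long flight. What remains of the history is so short that the change of measure costs almost nothing. This summation is in the spirit of the polymer expansion of [2], and uses splitting as in [17].

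Section 1 describes the model and Section 2 states the results. In Section 3 we reduce them to three propositions, which are proved in Sections 4–8.

## 1. Model Description.

### 1.1 Collisions and heat baths

The rectangle $[0,2N]\times[-1,1]$ contains $N$ disks of radius $R<1$ with centers $(2j-1,0)$ and moment of inertia $\eta R^2$. Particles have mass one and reflect specularly from the horizontal sides. If $\omega_j$ is the angular velocity of disk $j$, put $u_j=\sqrt\eta R\omega_j$.

We describe a disk collision by its position $q$, the normal speed $p>0$ and the incoming tangential velocity $x$. The normal velocity changes sign, and the rule of [11, 19] reads

$$x'=ax+bu_j,\qquad u_j'=bx-au_j,\qquad a=\frac{1-\eta}{1+\eta},\quad b=\frac{2\sqrt\eta}{1+\eta}. \tag{1}$$

We assume throughout that $0<\eta<\infty$ and $\eta\neq1$, so that $0<|a|<1$. The angular positions of the disks affect nothing and are omitted. Simultaneous collisions, which have probability zero for our initial laws, are processed in a fixed order.

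The vertical sides absorb particles. The left bath injects a Poisson stream with intensity $ze^{-|v|^2/2}|v_1|\,dt\,dq_2\,dv$, where $z>0$. The intensity of the right bath carries the additional factor

$$e^{\xi\cdot e(v)},\qquad e(v)=(1,|v|^2/2),\qquad \xi\in\mathbb R^2 .$$

Thus the temperatures are $1$ and $1/(1-\xi_2)$. Any two Maxwellian baths have this form after a change of time unit. We write $\epsilon=|\xi|$.

### 1.2 The interior process

A *flight* is the motion of a particle between two consecutive disk collisions. It is *$L$-long* if it lasts more than $L$ units of time. Its *endpoints* are the times of the two collisions. After unfolding the wall reflections, a flight is a segment of length at least $2-2R$ between two disks with centers of the form $(2j-1,2k)$.

The first disk collision of a particle is an *input* and the last is an *output*. Let

$$d\lambda=ze^{-(p^2+x^2)/2}\,p\,dq\,dp\,dx .$$

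Free motion preserves the Maxwellian flux. Hence stationary baths produce a Poisson process of inputs. Its intensity is $dt\,d\lambda$ on collisions that come directly from the left bath, and $e^{\xi\cdot e}\,dt\,d\lambda$ on those that come directly from the right bath.

The state $X_t$ consists of $u_1,\dots,u_N$ and the particles in flight. It is a Markov process. The remaining particles are passive: those that have not met a disk form an independent Poisson field, and those past their output never act again. We write $P^\xi_t$ for the semigroup and $\mathbb P^\xi_\nu$ for the law with initial distribution $\nu$. The superscript is dropped when $\xi=0$.

Let $J_t\in\mathbb R^2$ be the sum of $e(v)$ over inputs from the right in $[0,t]$, minus the sum over outputs to the right. It records the particles and energy delivered by the right bath.

### 1.3 Equilibrium

Under the measure $\mu$, let the $u_j$ be independent standard Gaussians. Let the particles in flight form an independent Poisson field of intensity $ze^{-|v|^2/2}dq\,dv$, restricted to phase points that belong to flights.

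The map from $X_0$ and the inputs in $[0,t]$ to $X_t$ and the outputs is a bijection up to null sets. It conserves particle number and energy. It also preserves Liouville measure, because (1) is orthogonal. Reversal $\iota$ of all velocities conjugates it to its inverse. Therefore, as in [4], $\mu$ is invariant for $\xi=0$. Moreover, $\mathbb P_\mu$ is invariant under joint reversal of time and velocities, which exchanges inputs and outputs.

An $L$-long flight has $|v_1|\le 2N/L$. So under $\mathbb P_\mu$,

$$\text{the mean number of $L$-long flights in progress is }\le C/L,\quad\text{and they start at rate }\le C/L^2. \tag{2}$$

Constants $C,c>0$ may depend on $N,R,\eta,z$ and on exponents such as $K,\delta$, but not on $\xi$ or on time parameters. For measures, $\|\cdot\|$ is the total variation norm. The symbol $O(\epsilon^\infty)$ means $O(\epsilon^K)$ for every $K$.

## 2. Results.

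**Theorem 1.** *For small $\xi$ there are probability measures $\mu_\xi\le3\mu$, with $\mu_0=\mu$, having the following properties. For all $K,\delta>0$ there are $C,\epsilon_0>0$ such that, for $\epsilon\le\epsilon_0$ and $1\le t\le\epsilon^{-K}$:*

*(i) Every probability measure $\nu\le M\mu$ satisfies $\|\nu P^\xi_t-\mu_\xi\|\le CM\,t^{-1+\delta}$.*

*(ii) $\|\mu_\xi P^\xi_s-\mu_\xi\|\le C\epsilon^K$ for $0\le s\le\epsilon^{-K}$.*

*(iii) If $N\ge2$ and $\nu$ is carried by states with no flights, then $\|\nu P^\xi_t-\mu_\xi\|\ge 1/(Ct)$.*

*Furthermore, there are functions $h_\beta\in\bigcap_{p<\infty}L^p(\mu)$, $\beta\in\mathbb Z_+^2$, such that for every $i$*

$$\Big\|\mu_\xi-\sum_{|\beta|\le i}\xi^\beta h_\beta\,\mu\Big\|=O(\epsilon^{i+1}).$$

For equal baths, (i) and (iii) hold for all $t\ge1$.

**Theorem 2.** *The current $j(\xi)=\mathbb E^\xi_{\mu_\xi}J_1$ has an asymptotic expansion to all orders, and*

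$$j(\xi)=\mathbb L\xi+O(\epsilon^2),\qquad \mathbb L=\lim_{t\to\infty}\frac1{2t}\,\mathbb E_\mu\big[J_tJ_t^{\mathsf T}\big].$$

*The matrix $\mathbb L$ is symmetric and positive definite. For all $K,\delta>0$, small $\epsilon$ and integers $1\le t\le\epsilon^{-K}$,*

$$|\mathbb E^\xi_\mu J_t-t\,j(\xi)|\le Ct^\delta.$$

*Remark.* The constants are not uniform in $N$. The value $\eta=1$, at which the particle and the disk simply swap tangential velocities, is not covered. We use $a\ne0$ in Step 1 of Lemma 2 and throughout Sections 7 and 8.

## 3. Outline of Proof of Theorems 1 and 2

We first introduce regeneration times. We then state three propositions and deduce the theorems from them.

**Simple collisions.** A collision is *simple* if it is both an input and an output. Fix $c_0>0$ and suppose that $c_0\le|x|,|x'|\le V$. Take $p\in[p_0,2p_0]$ with $p_0$ small, and $q$ within $c/V$ of the top of a disk. The outgoing ray and the reversed incoming ray then rise with slopes between $c'/V$ and $(1-R)/(2N)$. They clear the other disks and reach the openings. Hence

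$$\text{these simple collisions fill a set of }(q,p)\text{ of }\ pe^{-p^2/2}dq\,dp\text{-measure }\ge c/V. \tag{3}$$

Rotating such a collision by $\pi$ about the center of the disk gives another simple collision. It has the same effect on the disk, and the two baths exchange roles.

**Resets.** Call $[k-1,k]$ the $k$-th *block*. Let $\varpi_k$ consist of its inputs and an independent uniform random variable. Choose $I=[1,1+h]$ with $0<h\le1$ and $|a|(1+h)<1$. A collision taking $u\in I$ to $u'\in-I$ has $x=(u'+au)/b<0$ and $x'=(u+au')/b>0$. So each disk has a set of $(q,p)$ of positive measure on which all such collisions are simple, come from the left bath and return to it. Fix these sets.

An integer $k\ge1$ is a *reset time* if the following hold.

- At time $k-1$ all $u_j\in I$, and no flight ends in the $k$-th block.
- The block has exactly $N$ inputs, one on each disk. Their $(q,p)$ lie in the fixed sets, and they send each $u_j$ into $-I$.
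- The uniform variable is below $c\exp(\sum_jx_j^2/2)$, where $c$ makes this quantity at most one.

The last condition cancels the Gaussian weight of the $x_j$. Given the first condition, the probability of a reset does not depend on the past. After a reset, $u$ is uniform on $(-I)^N$ and independent of the history up to time $k-1$.

Simple collisions take any $u\in[-2,2]^N$ into $I^N$ within one block with probability bounded below. Therefore:

$$\begin{gathered}\text{if }u\in[-2,2]^N\text{ at time $k$ and no current flight ends by $k+2$, then with probability}\ge c\\ \text{the time $k+2$ is a reset time with the same flights in progress.}\end{gathered}\tag{4}$$

A *renewal time* is a reset time with no flight in progress. The state at a renewal time has a fixed law $\nu_*\le C\mu$. Let $\tau$ be the first renewal time, and put

$$Q^\xi_k=\mathbb P^\xi_{\nu_*}(X_k\in\cdot\,,\ \tau>k),\qquad r_\xi(k)=\mathbb P^\xi_{\nu_*}(\tau>k),\qquad \pi_\xi(k)=\mathbb P^\xi_{\nu_*}(k\text{ is a renewal time}),$$

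with $\pi_\xi(0)=1$.

**Bubbles.** A *bubble* is an interval between two reset times at which exactly the same flights are in progress. A block of $[0,n]$ is *kept* if it lies in no bubble contained in $[0,n]$. Let $Y_k$ be the sum of $1+|v|^2$ over the inputs from the right in block $k$, and set

$$S_n=\sum_{k\text{ kept in }[0,n]}(1+Y_k).$$

The first two propositions concern equilibrium only.

**Proposition 1.** *Let $K,\delta>0$, let $n$ be large and let $n^\delta\le L\le n$. Outside an event of $\mathbb P_\mu$-probability $n^{-K}$:*

*(a) At most $n^\delta$ endpoints of $L$-long flights lie in $[0,L^{7/6}]$.*

*(b) The interval $[0,Ln^\delta]$ contains such an endpoint, or a reset time at which all flights in progress are $L$-long.*

**Proposition 2.** *For all $K,\delta>0$,*

$$\mathbb P_\mu\big(\max_{k\le n}S_k>n^\delta\big)\le Cn^{-K},\qquad \mathbb P_\mu(\tau>n)\le Cn^{-1+\delta}.$$

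**Proposition 3.** *Let $K,\delta>0$, let $\epsilon$ be small and put $n_*=\lceil\epsilon^{-K}\rceil$. If $\xi=0$, let $n_*$ be arbitrary. The following hold uniformly in $1\le k\le n_*$.*

*(a) For all measurable $A$, $\ \frac12\mu(A)-O(\epsilon^\infty)\le\mu P^\xi_k(A)\le2\mu(A)+O(\epsilon^\infty)$.*

*(b) $\mathbb P^\xi_\mu(\tau>k)+k\,r_\xi(k)+|\pi_\xi(k)-\pi_\xi(n_*)|\le Ck^{-1+\delta}$.*

*(c) There are $g_\beta\in\bigcap_{p<\infty} L^p(\mu)$, independent of $K$ and with $g_0$ a positive constant, such that for every $i$*

$$\sum_{k=0}^{n_*}Q^\xi_k=\sum_{|\beta|\le i}\xi^\beta g_\beta\,\mu+O(\epsilon^{i+1}+n_*^{-1/2}).$$

*Proof of Theorem 1 assuming Proposition 3.* Let $m_K=\pi_\xi(n_*)\sum_{k\le n_*}Q^\xi_k$, and let $f$ be the law of $\tau$ under $\mathbb P^\xi_\nu$. Decomposing at the last renewal time gives

$$\nu P^\xi_n=\mathbb P^\xi_\nu(X_n\in\cdot\,,\tau>n)+\sum_{k<n}(f*\pi_\xi)(n-k)\,Q^\xi_k .$$

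By (b), $|(f*\pi_\xi)(i)-\pi_\xi(n_*)|\le CMi^{-1+\delta}$. Splitting the sum at $k=n/2$, we obtain

$$\|\nu P^\xi_n-m_K\|\le CMn^{-1+\delta},\qquad n\le n_*. \tag{5}$$

For $s\in[0,1]$ and small $\epsilon$, the density of $\mu P^\xi_s$ is bounded in any given $L^p(\mu)$. Indeed, it is a conditional expectation of the Poisson likelihood ratio. So $\mu P_s^\xi\le n^\delta\mu$ apart from a mass $C/n$, and (5) extends to real times with $2\delta$ in place of $\delta$.

By (5), $\|m_K-m_{K'}\|=O(\epsilon^{K/2})$ for $K'>K$. Letting $K$ grow slowly enough as $\epsilon\to0$, we obtain measures $m$ with $\|m-m_K\|=O(\epsilon^{K/2})$ for every fixed $K$. By (a), $m$ lies between $\mu/2$ and $2\mu$ up to $O(\epsilon^\infty)$. Let $\mu_\xi$ be the normalization of $\min(m,2\mu)$. Then $\mu_\xi\le3\mu$ and $\mu_\xi=m+O(\epsilon^\infty)$.

Statement (i) now follows from (5) with a larger $K$, and the expansion follows from (c). For $n=\epsilon^{-2K}$, both $\mu P^\xi_n$ and $\mu P^\xi_{n+s}$ are within $O(\epsilon^K)$ of $\mu_\xi$. This gives (ii).

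For (iii), consider phase points with $|q_1-2|\le(1-R)/2$, $|v_1|\le c/t$ and $1\le|v_2|\le2$. They belong to flights that started more than $t$ ago. Such a flight is present with $\mu$-probability at least $c'/t$, and hence with $\mu_\xi$-probability at least $c'/(3t)$. Under $\nu P^\xi_t$ there is none. ∎

*Proof of Theorem 2 assuming Proposition 3.* Let $H(X)$ be one plus the particle number plus the energy. The function $\mathbb E^\xi_XJ_1$ is smooth in $\xi$, and each of its derivatives is $O(H)$. The remainders in the expansion of $\mu_\xi$ have densities bounded in $L^4(\mu)$. By interpolation the expansion also holds in $L^2(\mu)$. Hence $j$ has an expansion to all orders, with $j(0)=0$. Call its linear part $\mathbb L$.

To compare $\mathbb E^\xi_\mu(J_{k+1}-J_k)$ with $j(\xi)$, use Theorem 1(i) on $\{H\le k^{\delta}\}$. On the complement use Proposition 3(a), the bound $\mu_\xi\le3\mu$, and the trivial estimate $\mathbb E^\xi_\mu H(X_k)^2\le Ck^2$. The difference is $O(k^{-1+2\delta})$. Summing over $k$ proves the last assertion of the theorem.

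We identify $\mathbb L$ by a change of measure, as in [13]. Write $J_t=M_t-M_t'$, where $M_t$ and $M'_t$ are the centered input and output sums. Both have $L^2(\mathbb P_\mu)$-norm $O(\sqrt t)$. Time reversal exchanges them, so

$$\mathbb L_t:=\frac1{2t}\mathbb E_\mu[J_tJ_t^{\mathsf T}]=\frac1t\mathbb E_\mu[J_tM_t^{\mathsf T}].$$

For $1\le t\le\epsilon^{-2}$, the Poisson likelihood ratio on $[0,t]$ equals $1+\xi\cdot M_t+O_{L^2}(\epsilon^2t)$. Consequently

$$|j(\xi)-\mathbb L_t\xi|\le C(\epsilon^2t^{1/2}+t^{-1+\delta}).$$

Taking $\epsilon=t^{-3/4}$ shows that $\mathbb L_t\to\mathbb L$.

Finally, fix an open family of simple collisions as in (3) with $xx'>0$, together with their rotations by $\pi$. Given everything else, the choices between top and bottom are independent fair coins. Changing one choice changes $J_t$ by $\pm(2,(|v|^2+|v'|^2)/2)$. These vectors span $\mathbb R^2$, so the variance of $J_t$ in every direction is at least $ct$. ∎

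*Remark.* Particles past their output do not accumulate either. Estimate (2) also applies to their exit paths. By Proposition 3(a) and Hölder's inequality, under $\mathbb P^\xi_\mu$ exit paths lasting more than $L$ are produced at rate $O(L^{-2+\delta})$ for $t,L\le\epsilon^{-K}$.

## 4. Proof of Proposition 2

Let $\delta<1/7$. By stationarity, Proposition 1 applies simultaneously to all integer translates in $[0,n]$ and to any fixed number of values of $L$. The exceptional probability is smaller than every power of $1/n$.

Take an interval with integer endpoints and length at most $t$, where $n^{7\delta}\le t\le n$. Put $L=t^{6/7}$. Remove the blocks containing an endpoint of an $L$-long flight; by (a) there are at most $n^\delta$ of them. Consider a remaining piece of length greater than $2\lceil Ln^\delta\rceil$. By (b), within $\lceil Ln^\delta\rceil$ of each of its ends there is a reset time at which all flights are $L$-long. No such flight starts or ends in the piece, so these two times bound a bubble.

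Thus the blocks not yet covered by bubbles lie in at most $5n^\delta$ intervals of length at most $2n^\delta t^{6/7}$. Start from $[0,k]$ with $t=n$ and repeat $i$ times. At most

$$(5n^\delta)^i\,2^7n^{7\delta+(6/7)^i}$$

blocks are kept. The $Y_k$ have exponential tails. Choosing first $i$ large and then $\delta$ small proves the first estimate.

For the second, take $L=n^{1-\delta}$. By (2), an $L$-long flight meets $[0,n]$ with probability at most $Cn^{-1+2\delta}$. If none does, the reset time given by (b) is a renewal time. ∎

## 5. Proof of Proposition 3

Suppose that $k<l\le k'<l'$ and that $[k,k']$ and $[l,l']$ are bubbles. Every flight in progress at $k$ and $k'$ is in progress at $l$. Every flight in progress at $l$ and $l'$ is in progress at $k'$. So $[k,l']$ is a bubble. It follows that the maximal bubbles in $[0,n]$ are disjoint. Denote their lengths by $l_1,l_2,\dots$. They lie in $[2,n-1]$, and there are at most $S_n$ of them.

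The *skeleton* of $[0,n]$ consists of $X_0$, the maximal bubbles, the values of $u$ at their right ends, and the $\varpi_k$ of the kept blocks. There is one exception: of the block just before a maximal bubble we record only that it produces a reset. The skeleton determines $X_n$, $S_n$ and the event $\{\tau>n\}$.

Let $Z(\varpi_k)$ be the likelihood ratio of one block. It equals $\exp(\xi\cdot\sum e(v)-\psi(\xi))$, where the sum is over inputs from the right and $\psi$ is analytic with $\psi(0)=0$. In particular $|\log Z(\varpi_k)|\le C\epsilon(1+Y_k)$. By (4), $\pi_0(l)>0$ for $l\ge2$. Put $\theta(l)=\log(\pi_\xi(l)/\pi_0(l))$.

**Lemma 1.** *For any initial law, the density of the skeleton under $\mathbb P^\xi$ with respect to its law under $\mathbb P$ is*

$$W_n=\prod_{k\text{ kept}}Z(\varpi_k)\,\prod_ie^{\theta(l_i)}.$$

*Proof of Proposition 3 assuming Lemma 1.*

*Step 1: equilibrium.* Let $c_*>0$ be the stationary probability that a given integer is a renewal time. Decomposing the two-sided stationary process at its last renewal gives

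$$c_*\sum_kQ^0_k=\mu,\qquad c_*\sum_{k\ge n}r_0(k)=\mathbb P_\mu(\tau>n).$$

Since $r_0$ is decreasing, Proposition 2 gives $r_0(k)\le Ck^{-2+\delta}$. Together with $\nu_*\le C\mu$ and $S_k\le\sum_{j\le k}(1+Y_j)$, it also gives, for every $i$ and $\delta$,

$$\mathbb E_{\nu_*}[S_k^i;\ \tau>k]\le Ck^{-2+\delta}. \tag{6}$$

We use Wiener's lemma in the following form [6]. If $s\ge0$, $\sum_{k\ge0}(1+k)^s|r(k)|<\infty$, and the generating function of $r$ has no zero in the closed unit disk, then the convolution inverse $r^{-1}$ has the same summability. The renewal process is aperiodic, so this applies to $r_0$ for every $s<1$. The renewal identity $\pi_\xi*r_\xi\equiv1$ then gives $\inf_{l\ge2}\pi_0(l)>0$ and

$$\pi_\xi-\pi_0=-r_0^{-1}*(r_\xi-r_0)*\pi_\xi. \tag{7}$$

*Step 2: induction on time.* We claim that $|\theta(l)|\le A\epsilon$ for $2\le l\le n_*$, where $A$ is a large constant. Assume this for $l<n$. Then $|\log W_k|\le2A\epsilon S_k$ for $k\le n$.

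Note that $S_k\le S_{k-1}+1+Y_k$. So at the first $k$ with $S_k>\epsilon^{-1/2}$, either $1+Y_k>\epsilon^{-1/2}$, or $S_k\le2\epsilon^{-1/2}$ and hence $W_k\le2$. Lemma 1 and Proposition 2 now give

$$\mathbb P^\xi_\mu\big(\max_{k\le n}S_k>\epsilon^{-1/2}\big)=O(\epsilon^\infty).$$

Therefore, for $\nu\in\{\mu,\nu_*\}$, $k\le n$ and every event $E$ determined by the skeleton of $[0,k]$,

$$\mathbb P^\xi_\nu(E)=\mathbb E_\nu[W_k;\ E,\ S_k\le\epsilon^{-1/2}]+O(\epsilon^\infty). \tag{8}$$

By (6), this implies

$$|r_\xi(k)-r_0(k)|\le CA\epsilon k^{-2+\delta}+O(\epsilon^\infty). \tag{9}$$

A direct comparison of the inputs also gives $|r_\xi(k)-r_0(k)|\le C\epsilon k$. Use this for $k\le T_0$, and use (9) with $\delta=1/2$ for $k>T_0$. Then (7) yields

$$|\theta(n)|\le CT_0^2\epsilon+CAT_0^{-1/2}\epsilon+O(\epsilon^\infty).$$

Choose $T_0$ so that $CT_0^{-1/2}\le1/2$, then $A$ large, then $\epsilon$ small. The induction closes.

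*Step 3: parts (a) and (b).* On $\{S_k\le\epsilon^{-1/2}\}$ we have $1/2\le W_k\le2$. So (8) gives (a) and the first two bounds in (b). By (9), $r_\xi-r_0$ restricted to $[0,n_*]$ has norm $O(\epsilon)$ in the convolution algebra with weight $(1+k)^{1-2\delta}$. A Neumann series gives

$$\sum_{k\le n_*}(1+k)^{1-2\delta}|r_\xi^{-1}(k)|\le C.$$

Since $r_\xi^{-1}(k)=\pi_\xi(k)-\pi_\xi(k-1)$, the last bound in (b) follows.

*Step 4: part (c).* We show by induction on $i$ that $\theta$ equals a polynomial in $\xi$ up to $O(\epsilon^{i+1})$, uniformly on $[2,n_*]$. The coefficients will be bounded sequences independent of $K$. Step 2 is the case $i=0$.

For $k\le T_0$ the function $r_\xi(k)$ is analytic in $\xi$. For $k>T_0$ expand the exponential $W_k$ in (8). By (6), all coefficients and remainders are summable over $k$. Insert the result into (7). The induction hypothesis determines, up to $O(\epsilon^{i+2})$, every term of degree at least two in $(\xi,\theta)$. Hence

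$$\theta=\mathcal K\theta+\text{a polynomial in }\xi+O(\epsilon^{i+2}),$$

where

$$\mathcal K\theta=-\frac{\pi_0*r_0^{-1}*\mathcal L\theta}{\pi_0},\qquad \mathcal L\theta(k)=1_{k>T_0}\,\mathbb E_{\nu_*}\Big[\sum_j\theta(l_j);\ \tau>k\Big].$$

By the choice of $T_0$, $\mathcal K$ has norm at most $1/2$ on bounded sequences. Also, $\mathcal K\theta(n)$ involves only the values $\theta(l)$ with $l<n$. Inverting $1-\mathcal K$ completes the induction.

Expanding (8) once more gives (c), with coefficients of the form

$$\sum_k\mathbb E_{\nu_*}[\Phi_k;\ X_k\in\cdot\,,\tau>k],\qquad|\Phi_k|\le CS_k^{|\beta|}.$$

Their densities lie in every $L^p(\mu)$ by (6), Jensen's inequality and the identity $c_*\sum Q_k^0=\mu$. ∎

*Proof of Lemma 1.* Let $[k,k']$ be a maximal bubble. The flights in progress at $k$ touch no disk before $k'$. The rest of the system therefore evolves as a process started from $\nu_*$ with a renewal at time $k'-k$.

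Replace this evolution, and the reset that starts it, by any other with the same final $u$. Nothing else changes. The bubble remains maximal, because a bubble crossing one of its ends would merge with it and produce a larger bubble in the original history. Thus the histories with a given skeleton are obtained by filling in the maximal bubbles freely and independently.

The fillings of $[k,k']$ have total weight $\pi_\xi(k'-k)\,\nu_*(du)$. The preceding reset has no input from the right, so its probability changes by the constant factor $Z=e^{-\psi(\xi)}$. The set of possible skeletons does not depend on $\xi$. Taking the ratio of weights gives $W_n$. ∎

## 6. Proof of Proposition 1

From now on $\xi=0$. Fix $K$ and $\delta<1/10$. It suffices to prove the proposition with $5\delta$ in place of $\delta$. Put

$$\ell=(\log n)^2,\qquad w=n^{-\delta},\qquad\Lambda=w^{-2}.$$

Give each disk a Poisson clock of rate $\Lambda$. When it rings, and if $|u_j|\le\ell$, replace $u_j$ by an independent standard Gaussian conditioned on $[-\ell,\ell]$. We call the result the *thermostatted process* and write $\tilde P_t$ and $\tilde{\mathbb P}$ for it. It preserves $\mu$ and has the same reversibility as the original process.

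A trajectory is *regular* on a time interval if the following hold there.

- (R1) At most $\ell$ flights are in progress at any time, and each unit interval has at most $\ell$ inputs. Flights and inputs have speed at most $\sqrt\ell$, and all $|u_j|\le\ell$.
- (R2) Each interval of length $w$ contains a ring of every clock and at most $k_0$ collisions.
- (R3) Every collision has $p\ge n^{-K_1}$.

For large constants $k_0$ and $K_1$,

$$\tilde{\mathbb P}_\mu(\text{irregular on }[0,n^2])\le n^{-K-7}. \tag{10}$$

Indeed, (R1) follows from Poisson and Gaussian tails, since $|a|\ell+\sqrt\ell\le\ell$. Under (R1) a particle collides at most once in time $2w$. The number of particles that collide in a given interval of that length is Poisson with mean $O(w)$, which gives (R2). Finally, collisions with $p<n^{-K_1}$ occur at rate $O(n^{-2K_1})$.

We need two $\iota$-invariant sets of states. The set $V_L$ consists of the states containing an $L$-long flight that is within time $1$ of one of its endpoints. The set $C_L$ consists of the states in which all flights are $L$-long and $u\in[-2,2]^N$.

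**Lemma 2 (Comparison).** *Let $V\subset G$ be $\iota$-invariant, $T\in\mathbb N$ and $m\ge1$. Suppose that for all $X\in G$*

$$\sum_{k=0}^T\tilde{\mathbb P}_X(X_0,\dots,X_k\in G,\ X_k\in V)\le m.$$

*Then the original process satisfies, for all $s\ge0$,*

$$\mathbb P_\mu\big(X_0,\dots,X_T\in G,\ \#\{k\le T:X_k\in V\}\ge s\big)\le2e^{-cs/(\ell\Lambda m)}.$$

**Lemma 3 (Long flights are rare).** *Let $1\le L\le n$ and $1\le T\le n^2-1$. Start the thermostatted process from any state. The expected number of $L$-long flights meeting $[0,T]$, counted on the event of regularity on $[0,T+1]$, is at most $\ell^C(1+TL^{-7/6})$.*

**Lemma 4 (Emptying).** *There is $\delta_1\in(0,\delta)$ with the following property. Put $T_1=\lfloor n^{\delta_1}\rfloor$ and $L_1=T_1^{12/13}$. From any state, with $\tilde{\mathbb P}$-probability at least $c$, one of the following occurs:*

- *the trajectory is irregular on $[0,T_1+2]$;*
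- *an $L_1$-long flight has an endpoint in $[0,T_1+1]$;*
- *$X_{T_1+1}\in C_{L_1}$.*

*Proof of Proposition 1 assuming Lemmas 2–4.* Let $G$ be the set of states $X$ such that, from both $X$ and $\iota X$, the $\tilde{\mathbb P}$-probability of irregularity on $[0,n^2]$ is at most $n^{-3}$. By (10), $\mu(G^c)\le2n^{-K-4}$. So, apart from probability $O(n^{-K-2})$, the original process is in $G$ at all integer times up to $n^2$. States in $G$ have at most $\ell$ flights.

(a) Take $V=V_L\cap G$ and $T=\lceil L^{7/6}\rceil$. Each $L$-long flight accounts for at most four visits to $V_L$. By Lemma 3, the hypothesis of Lemma 2 holds with $m=\ell^C$. Hence, apart from a probability smaller than every power of $1/n$, there are at most $n^{3\delta}$ visits. These account for at most $2\ell n^{3\delta}$ endpoints.

(b) Put $T_2=Ln^\delta$ and start the thermostatted process in $G$. Let $p_k$ be the probability that it is regular on $[0,n^2]$ and that a flight of duration in $(L_1,L]$ meets $[k,k+T_1+1]$. Summing Lemma 3 over $L'=2^iL_1\le L$ gives

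$$\sum_{k\le T_2}p_k\le\ell^C\sum_{L'}(L'+T_1)\big(1+T_2L'^{-7/6}\big)\le\ell^{C'}\big(L+T_2L_1^{-1/12}\big)=o(T_2).$$

Choose $k\le T_2$ with $p_k=o(1)$ and apply Lemma 4 at time $k$. It follows that, with probability at least $c/2$, the process visits $V_L\cup C_L$ at an integer time before $2T_2$.

By the Markov property, Lemma 2 therefore applies with both sets equal to $G\setminus(V_L\cup C_L)$ and with $m=CLn^\delta$. So, apart from a negligible probability, the original process visits $V_L\cup C_L$ in every interval of length $Ln^{4\delta}$ contained in $[0,n^2]$.

Suppose $[0,Ln^{5\delta}]$ contains no endpoint of an $L$-long flight. Then it contains at least $cn^\delta$ visits to $C_L$, spaced at least $2$ apart, to which (4) applies. The probability that all these attempts fail is at most $(1-c)^{cn^\delta}$. ∎

*Proof of Lemma 2.* Norms and inner products are those of $L^2(\mu)$. Resampling $u_j$ is an orthogonal projection $\Pi_j$. Put $D=\sum_j(1-\Pi_j)$, so that the two generators differ by the bounded operator $-\Lambda D$.

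*Step 1: the baths dissipate $D$.* For an input $\zeta$, let $X^\zeta$ be the state just after it. The variance identity for Poisson martingales (see [12]), applied to $P_{1-t}f(X_t)$, reads

$$\|f\|^2-\|P_1f\|^2=\int_0^1\!\!\iint|P_sf(X^\zeta)-P_sf(X)|^2\,\mu(dX)\,\lambda(d\zeta)\,ds .$$

We keep only simple collisions with disk $j$ and freeze all variables except $u=u_j$. Let $x,u$ be independent standard Gaussians, let $x',u'$ be given by (1), and put

$$E=\{|u|,|u'|\le\ell,\ \ |x|,|x'|\ge c_0\}.$$

For a function $F(u)$ set $g=(1-\Pi_j)F$. It has mean zero and vanishes outside $[-\ell,\ell]$. The Gaussian pair $(u,u')$ has correlation $-a$, so

$$\mathbb E(g(u')-g(u))^2\ge2(1-|a|)\,\mathbb Eg^2.$$

Since $a\ne0$, we can choose $c_0$ so that $\mathbb P(E^c\mid u)\le(1-|a|)/4$ for $|u|\le\ell$. By the symmetry $(x,u)\leftrightarrow(x',u')$, the event $E^c$ contributes at most $(1-|a|)\mathbb Eg^2$ to the left side. On $E$ we have $g(u')-g(u)=F(u')-F(u)$, and (3) applies with $V=C\ell$. Summing over $j$,

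$$\|f\|^2-\|P_1f\|^2\ge\frac c\ell\int_0^1\langle P_sf,DP_sf\rangle\,ds .$$

*Step 2: one unit of time.* Write $A=P_1$ and $\tilde A=\tilde P_1$. The generator of $P_t^*$ is dissipative, so

$$\|g\|^2-\|\tilde A^*g\|^2\ge2\Lambda\int_0^1\langle\tilde P^*_sg,D\tilde P^*_sg\rangle\,ds.$$

Duhamel's formula gives $A-\tilde A=\Lambda\int_0^1\tilde P_{1-s}DP_s\,ds$. By the Cauchy–Schwarz inequality, with $B=C\ell\Lambda$,

$$|\langle g,(A-\tilde A)f\rangle|^2\le B\,\big(\|g\|^2-\|\tilde A^*g\|^2\big)\big(\|f\|^2-\|Af\|^2\big). \tag{11}$$

*Step 3: an exponential moment.* Let $\gamma=1/(24mB)$. Define, backwards in $k$,

$$\phi_T=1_G,\qquad f_k=(1+\gamma1_V)\phi_k,\qquad\phi_{k-1}=1_GAf_k .$$

Put $h_k=1_V\phi_k$, $\ Y^2=\sum_{k=0}^T\|h_k\|^2$ and $\Delta=\sum_{k=1}^T(\|f_k\|^2-\|Af_k\|^2)$. Telescoping gives

$$\|f_0\|^2+\Delta\le1+3\gamma Y^2. \tag{12}$$

Now define, forwards, $g_{-1}=0$ and $g_k=1_G\tilde A^*g_{k-1}+h_k$. Then

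$$\sum_k\langle g_k,h_k\rangle=\sum_{i\le k}\tilde{\mathbb E}_\mu[h_i(X_i)h_k(X_k);\ X_i,\dots,X_k\in G]\le mY^2 .$$

Here we bounded the product by half the sum of the squares, on the event $X_i,X_k\in V$, and used the hypothesis in both directions of time. Since $\|g_k\|^2-\|\tilde A^*g_{k-1}\|^2\le2\langle g_k,h_k\rangle$, it follows that

$$\|g_T\|^2+\sum_{k<T}\big(\|g_k\|^2-\|\tilde A^*g_k\|^2\big)\le2mY^2 .$$

Summation by parts, followed by (11), gives

$$Y^2\le\sum_k\langle h_k,f_k\rangle=\langle g_T,1_G\rangle+\sum_{k<T}\langle g_k,(A-\tilde A)f_{k+1}\rangle+\gamma\sum_k\langle g_k,h_k\rangle\le Y\sqrt{2m(1+B\Delta)}+\gamma mY^2 .$$

Hence $Y^2\le8m(1+B\Delta)$, and (12) yields $\|f_0\|^2\le2$. But $\int f_0\,d\mu$ is the $\mathbb P_\mu$-expectation of $(1+\gamma)^{\#\{k\le T:X_k\in V\}}$ on the event $X_0,\dots,X_T\in G$. Markov's inequality finishes the proof. ∎

## 7. Long Flights in the Thermostatted System

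This section proves Lemma 3.

A *slot* is the time between two consecutive rings of one disk. The *initial* slot of a disk runs from time $0$ to its first ring. Condition on $X_0$, the inputs and the ring times. Each non-initial slot still has an independent random starting value $U$ of its disk.

We explore the slots that start before time $T$, in the order of their starting times. On reaching a slot, we list the inputs and the already known flights that arrive in it. We stop if the data seen so far violate (R1)–(R3), or if more than $\ell^2(T+1)$ collisions have been listed. Otherwise we reveal $U$ and compute the outgoing flights.

These flights have speed at most $3\ell$. They therefore last at least $c/\ell>2w$ and end in slots that come later in the order. On a trajectory that is regular on $[0,T+1]$, the exploration never stops and reproduces the trajectory. So it suffices to make all estimates for the exploration.

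By (1), the $(i+1)$-st particle in a non-initial slot leaves with tangential velocity

$$x'=b(-a)^iU+\text{a quantity known before $U$ is revealed},\qquad i<k_0. \tag{13}$$

Since $a\ne0$, every such $x'$ has a bounded conditional density, supported in $[-2\ell,2\ell]$. We call a departure *random* if $x'$ has such a density and $n^{-K_1}\le p\le\sqrt\ell$.

**Lemma 5 (Grazing collisions).** *For a random departure, let $p_+$ be the normal speed at the next collision, with $p_+=\infty$ if there is none. For $\sigma\ge n^{-K_1}$,*

$$\mathbb P(p_+\le\sigma)\le C\ell\sigma^2/p .$$

**Lemma 6 (Nearly vertical flights).** *Let a flight make an angle at most $\vartheta$ with the vertical, and angles $\phi,\phi_+$ with the normals at its ends. Then $|\cos^2\phi-\cos^2\phi_+|\le C\vartheta$. If its length exceeds $4$, both $\cos^2\phi$ and $\cos^2\phi_+$ are at most $C\vartheta$.*

*Proof of Lemma 3 assuming Lemmas 5 and 6.* Put $y=1/p$ for an explored collision and $y=0$ otherwise. Let $y_+$ be the value at the particle's next collision. Integrating Lemma 5 gives, conditionally on the earlier slots,

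$$\mathbb Ey_+\le C\sqrt{\ell y}\le y/2+C'\ell,\qquad\mathbb E[y_+;\ p_+\le\rho]\le C\ell\rho\,y. \tag{14}$$

Let $i_0=\lceil\log_2\log n\rceil$. Since $y\le n^{K_1}$, Jensen's inequality shows that

$$\mathbb Ey\le C\ell\quad\text{after $i_0$ or more consecutive random departures.} \tag{15}$$

There are $O(\ell)$ particles that are present at time $0$ or collide in an initial slot. We disregard their first $i_0+1$ collisions, and one more at each later use of Lemma 5. This loses at most $\ell^2$ flights.

Let $\Sigma$ be the expected sum of $y$ over the remaining collisions. It is finite. Inputs contribute $O(T)$ to it, because $\lambda$ contains the factor $p\,dp$. By (14) and (15),

$$\Sigma\le C\ell^2+CT+\Sigma/2+C\ell^3T,\qquad\text{so}\qquad\Sigma\le C\ell^3T.$$

Put $\sigma=C\sqrt{\ell/L}$ and $\rho=L^{-1/6}$. An $L$-long flight of speed $s$ makes an angle $O(1/(Ls))$ with the vertical. By Lemma 6 it starts with $\cos^2\phi\le C/(Ls)$, and hence with $p\le\sigma$. We distinguish three cases.

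*Case 1: $s\le\rho$.* By Lemma 5 and the bound on $\Sigma$, the expected number of collisions with $p\le\sigma$ is at most $\ell^C\sigma^2T$. By (13), each has conditional probability $O(\rho)$ of giving $|x'|\le\rho$.

In the other two cases $s>\rho$, so the tangent at the starting point is within $CL^{-5/12}$ of vertical.

*Case 2: the flight starts at an input.* Inputs at such points with $p\le\sigma$ occur at rate $O(\sigma^2\rho)$.

*Case 3: there is a preceding flight.* Let $s_-$ be its speed and $p_-$ the normal speed at its start. If $s_-\le\rho$, then $p_-\le\rho$. Otherwise the preceding flight arrives within angle $C\sigma/\rho$ of the tangent, and so within $C\sigma/\rho$ of vertical. Lemma 6 then gives $p_-^2\le C\ell\sigma/\rho$. Either way $p_-\le C\ell\rho$. By (14), the expected sum of $y$ over collisions with normal speed at most $C\ell\rho$ is at most $\ell^C\rho T$. By Lemma 5, the expected number of them that are followed by $p\le\sigma$ is at most $\ell^C\sigma^2\rho T$.

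Each case contributes at most $\ell^CTL^{-7/6}$. ∎

*Proof of Lemma 5.* Fix the starting point and $\kappa\le1$. Consider a disk whose center is at distance $d\ge2-R>R$. The directions that hit it with $\cos^2\phi_+\le\kappa$ have measure $O(\kappa/d)$. The disks lie in $N$ columns, so the sum over $d\le1/\kappa$ is $O(\kappa\log(2/\kappa))$. The directions that reach farther disks are within $O(\kappa)$ of vertical. The total measure is thus $O(\kappa\log(2/\kappa))$.

On a dyadic range of outgoing speeds of order $s$, take $\kappa=\min(1,C\sigma^2/s^2)$. Since $dx'=(s^2/p)\,d\phi$, this range contributes at most $C\sigma^2(\log n)/p$. There are $O(\log n)$ ranges. ∎

*Proof of Lemma 6.* We may assume that $\vartheta$ is small. The line of the flight passes at distance $R|\sin\phi|$ from the center of the first disk. Its distances to two vertically adjacent centers differ by at most $2\vartheta$. If $R|\sin\phi|<R-2\vartheta$, the flight therefore ends on the adjacent disk. Its length is then less than $4$, and $\big||\sin\phi|-|\sin\phi_+|\big|\le2\vartheta/R$. The same argument applies from the other end. In the remaining case both squared cosines are at most $4\vartheta/R$. ∎

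## 8. Emptying the Thermostatted System

This section proves Lemma 4. We show that a particle soon stops sharing slots with other particles. It then meets an independent disk velocity at each collision, and leaves.

**Lemma 7 (Separation).** *There is $c_1\in(0,1)$ with the following property. Put $M=w^{-c_1}$ and $T_1=\lfloor M^{1/10}\rfloor$.*

*(a) A random departure leads to a collision within time $w$ of a given time with probability at most $C\ell^2\sqrt w$.*

*(b) Let two particles depart from the same non-initial slot, one of them with $p\ge1/M$. The probability that their next collisions occur before $T_1+1$ and within time $w$ of each other is at most $C(\ell T_1)^2/M$.*

**Lemma 8 (One particle).** *Let a particle meet, at every collision, an independent standard Gaussian $U$ conditioned on $[-\ell,\ell]$. Start at any collision with speed at most $\sqrt\ell$. With probability at least $e^{-C\log^2\ell}$, within $\ell$ collisions the particle leaves or has a collision with $p<n^{-K_1}$.*

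*Proof of Lemma 4 assuming Lemmas 7 and 8.* Take $\delta_1=c_1\delta/10$ and explore up to time $T_1$. Call the particles present at time $0$ *old* and the others *new*. We claim that, with probability $1-o(1)$ uniformly in the initial state, either the trajectory is irregular or the following three statements hold up to time $T_1$.

*1. No input occurs in $[0,w]$, and no slot contains both an old and a new particle.* Consider the first slot that contains both. The two particles cannot have come from the same slot. If at least one came from a non-initial slot, apply Lemma 7(a) to the later such departure. A union bound over the $O(\ell^4T_1^2)$ pairs gives $o(1)$. Otherwise an input falls within $w$ of one of $O(\ell)$ times determined by $X_0$ and the rings. This has probability $O(\ell w)$.

*2. From its $(i_0+3)$-rd collision on, each old particle is alone in its slots.* By (15) and a union bound, all its departures from the $(i_0+2)$-nd on have $p\ge1/M$, apart from total probability $\ell^CT_1/M$. Now use Lemma 7(b) for particles that leave the same slot, and Lemma 7(a) for all other arrivals. The total error is at most $\ell^C(T_1^4/M+T_1^2\sqrt w)=o(1)$.

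*3. No old particle makes more than $T_1/(3L_1)$ collisions.* While it is alone in its slots, an old particle follows the chain of Lemma 8. Apply that lemma repeatedly. Each attempt succeeds with probability $n^{-o(1)}$, whereas $T_1/L_1$ is a positive power of $n$.

Suppose the trajectory is regular and no $L_1$-long flight has an endpoint in $[0,T_1+1]$. By statement 3, each old particle has either left by time $T_1$, or spends the whole interval in one $L_1$-long flight. By statement 1, the new particles move exactly as in the process that starts with no particles and $u=0$ and is driven by the same noise.

Let $E$ be the event that this last process has no flight in progress at time $T_1$. Its probability does not depend on the initial state. Applying statement 1 to the stationary process gives

$$\tilde{\mathbb P}(E)\ge\mu(\text{no flights})-o(1)\ge c.$$

Independently of $E$, with probability at least $c$ the next block has no input, every clock rings in it, and the last values drawn lie in $[-2,2]$. On all these events $X_{T_1+1}\in C_{L_1}$. ∎

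*Proof of Lemma 7.* (a) Let $t$ be the prescribed duration of the flight. We may assume $t\ge c/\ell$. After free motion for time $t$, the particle must be within $C\ell w$ of a circle. As $x'$ varies, its position moves at speed $t$ along a segment of length $4\ell t$. This segment meets the $C\ell w$-neighborhoods of at most $C(1+\ell t)$ circles, each in a set of length at most $C\sqrt{\ell w}$. Dividing by $t$ gives the bound.

(b) Fix the two target disks; there are $O((\ell T_1)^2)$ choices. Let $x$ now denote the outgoing tangential velocity of the particle with $p\ge1/M$. By (13), that of the other particle is $\alpha+\beta x$. Here $|\alpha|\le C\ell$, and $\beta$ is one of finitely many nonzero integer powers of $-a$. In particular $\beta^2\ne0,1$.

Let $(h,y)$ be the normal and tangential components of the vector from the first particle's starting point to the center of its target. Let $s$ be the reciprocal of its flight time. Then

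$$F(x,s):=(x-ys)^2+(p-hs)^2-R^2s^2=0 .$$

If the two collisions are within time $w$ of each other, the data $(\bar p,\bar h,\bar y)$ of the second particle satisfy

$$\bar F(x,s):=(\alpha+\beta x-\bar ys)^2+(\bar p-\bar hs)^2-R^2s^2=O(\ell^3w).$$

The conic $F=0$ is irreducible, because $p\ne0$. Suppose $\bar F$ were a multiple of $F$. Completing the square in $x$ would give

$$(\bar p-\bar hs)^2-R^2s^2=\beta^2\big[(p-hs)^2-R^2s^2\big].$$

The constant terms give $\bar p^2=\beta^2p^2$, while the discriminants give $\bar p^2=\beta^4p^2$. This is impossible. By Bézout's theorem, $F$ and $\bar F$ have at most four common zeros.

For $M\ge2$, let $m(M)$ be the minimum of $\max_i|\bar F(x_i,s_i)|$. The minimum is taken over all parameters in $[-M,M]$ with $p\ge1/M$, and over all five-tuples of points of $\{F=0\}\cap[-M,M]^2$ whose $x$-coordinates are $1/M$-separated. It is positive by compactness, and semialgebraic in $M$ by the Tarski–Seidenberg theorem. A positive semialgebraic function of one variable is bounded below by a power at infinity [5]. So $m(M)\ge M^{-C_1}$ for large $M$, with some $C_1\ge1$.

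Take $c_1=1/(2C_1)$, so that $m(M)\ge\sqrt w$. All our parameters are $O(\ell T_1)$, hence at most $M$. The set of bad $x$ thus contains no five $1/M$-separated points, and so has measure at most $8/M$. ∎

*Proof of Lemma 8.* Unfolding may change the sign of $U$, which does not affect its law.

*Step 1: slowing down.* We claim that from speed $s\ge s_0$, with probability at least $s^{-C}$, the particle leaves or slows to $(1-c)s$ within $C\log s$ collisions. We will prescribe bounded values of $U$. Each collision then raises the squared speed by at most a constant. A collision at angle $|\phi|\ge\phi_0$ to the normal multiplies the speed by at most $(1-b^2\sin^2\phi_0)^{1/2}+C/s$. So it suffices to force one such collision, and we may assume that the speed stays above $s/2$.

While all angles are below a small $\phi_0$, the flights have bounded length by Lemma 6. Each flight nearly retraces the previous one. The particle thus bounces between a fixed pair of disks, near their line of centers. Up to translation there are finitely many such pairs.

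Let $R\chi$ be the transverse position and $\psi$ the transverse slope just after a collision. For $U=0$, the map from one collision to the next is smooth, does not depend on the speed, and fixes $(0,0)$. Its linear part is

$$\chi_+=\chi+\kappa\psi,\qquad\psi_+=a\psi+(1+a)\chi_+,$$

where $\kappa R>0$ is the gap between the disks. The determinant is $a$, and the characteristic polynomial equals $-\kappa(1+a)<0$ at $1$. So the fixed point is a saddle. The $\psi$-direction is not an eigendirection, and is therefore transversal to the stable manifold.

Let $\Psi$ be a smooth defining function of the local stable manifold. For $|U|\le1$ we have $|\Psi_+|\ge(1+c)|\Psi|-C/s$. Also, $\Psi_+$ is monotone in $U$ with slope at least $c/s$ in absolute value. At the second collision prescribe $M_0\le|U|\le M_0+1$, with the sign that gives $|\Psi|\ge cM_0/s$. At all other collisions prescribe $|U|\le1$. If the constant $M_0$ is large, $|\Psi|$ grows geometrically. The small-angle motion then ends within $C\log s$ collisions, which proves the claim.

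After $O(\log\ell)$ such rounds the speed is at most $s_0$. This takes $O(\log^2\ell)$ collisions and has probability at least $e^{-C\log^2\ell}$.

*Step 2: leaving the grazing region.* Prescribe $|U|\le1$ for the next $i_0=O(\log\ell)$ collisions. The squared speed stays below $C\log\ell$. Estimate (15) still holds under this conditioning. So, with conditional probability at least $1/2$, either the conclusion of the lemma has occurred or the next collision has $p\ge c/\ell$.

*Step 3: reaching an opening.* As in [3, 19], consider polygonal paths that meet disks only at their vertices, and there transversally. Let $O$ be the set of boundary points of disks that are joined to an opening by such a path. It is open and contains the top of every disk.

It is also closed. Indeed, take a transversal segment from a limit point $q$ of $O$. It ends either at an opening or at a point that is joined transversally to all points near $q$. So $O$ consists of all boundary points.

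By compactness there are $k_1\in\mathbb N$ and $\alpha>0$ with the following property. From any boundary point the particle can be led out in at most $k_1$ steps. Each step allows an interval of directions of length $\alpha$, and all angles with the tangents are at least $\alpha$. Along such a route the normal speeds remain comparable to $p$. Each step asks $U$ to lie in an interval of length at least $cp$ within $|U|\le C\sqrt{\log\ell}$. The whole route therefore has probability at least $\ell^{-C}$. ∎

## References

1. P. Bálint, K. K. Lin, L.-S. Young, Ergodicity and energy distributions for some boundary driven integrable Hamiltonian chains, *Commun. Math. Phys.* 294 (2010).
2. W. De Roeck, A. Kupiainen, 'Return to equilibrium' for weakly coupled quantum systems: a simple polymer expansion, *Commun. Math. Phys.* 305 (2011).
3. J.-P. Eckmann, P. Jacquet, Controllability for chains of dynamical scatterers, *Nonlinearity* 20 (2007).
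4. J.-P. Eckmann, L.-S. Young, Nonequilibrium energy profiles for a class of 1-D models, *Commun. Math. Phys.* 262 (2006).
5. J. Bochnak, M. Coste, M.-F. Roy, *Real Algebraic Geometry*, Springer, 1998, Section 2.6.
6. I. Gelfand, D. Raikov, G. Shilov, *Commutative Normed Rings*, Chelsea, 1964.
7. A. Haraux, Une remarque sur la stabilisation de certains systèmes du deuxième ordre en temps, *Portugal. Math.* 46 (1989).
8. T. Kato, Wave operators and similarity for some non-selfadjoint operators, *Math. Ann.* 162 (1966).
9. R. Z. Khas'minskii, On positive solutions of the equation $\mathfrak Au+Vu=0$, *Theory Probab. Appl.* 4 (1959).
10. K. Khanin, T. Yarmola, Ergodic properties of random billiards driven by thermostats, *Commun. Math. Phys.* 320 (2013).
11. H. Larralde, F. Leyvraz, C. Mejía-Monasterio, Transport properties of a modified Lorentz gas, *J. Stat. Phys.* 113 (2003).
12. G. Last, M. D. Penrose, Poisson process Fock space representation, chaos expansion and covariance inequalities, *Probab. Theory Relat. Fields* 150 (2011).
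13. J. L. Lebowitz, H. Rost, The Einstein relation for the displacement of a test particle in a random environment, *Stochastic Process. Appl.* 54 (1994).
14. Y. Li, L.-S. Young, Nonequilibrium steady states for a class of particle systems, *Nonlinearity* 27 (2014).
15. Y. Li, L.-S. Young, Polynomial convergence to equilibrium for a system of interacting particles, *Ann. Appl. Probab.* 27 (2017).
16. C. Mejía-Monasterio, H. Larralde, F. Leyvraz, Coupled normal heat and matter transport in a simple model system, *Phys. Rev. Lett.* 86 (2001).
17. E. Nummelin, A splitting technique for Harris recurrent Markov chains, *Z. Wahrsch. Verw. Gebiete* 43 (1978).
18. K. Rateitschak, R. Klages, G. Nicolis, Thermostating by deterministic scattering: the periodic Lorentz gas, *J. Stat. Phys.* 99 (2000).
19. T. Yarmola, Ergodicity of some open systems with particle-disk interactions, *Commun. Math. Phys.* 304 (2011); arXiv:1301.4034.
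20. T. Yarmola, Sub-exponential mixing of open systems with particle-disk interactions, *J. Stat. Phys.* 156 (2014).
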